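\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[The Ginzburg--Landau $\Gamma$-limit with unbounded vorticity]
{A short proof of the Ginzburg--Landau $\Gamma$-limit\\ with unbounded vorticity, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Baldo, Jerrard, Orlandi and Soner computed the $\Gamma$-limit of the three-dimensional Ginzburg--Landau functional at energy scales $|\log\ep|\ll g_\ep\ll\ep^{-2}$. We give a short, self-contained proof of their theorem in which no vortex is ever located or placed. Compactness and the lower bound follow by applying the inequality $|d|\le d^2$ to the winding number on every circle and using Plancherel's theorem. The recovery sequence is a truncated Gaussian random field, whose expected energy is computed pointwise. The proof works in every dimension and confirms their conjecture that in dimension $n\ge4$ the limit involves the mass norm of the vorticity.
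\end{abstract}

\maketitle

\section{Introduction}

\subsection{The theorem}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. For $u=u^1+iu^2\in H^1(\Omega;\C)$ put
\[
E_\ep(u)=\int_\Omega e_\ep(u),\qquad e_\ep(u)=\frac12|\nabla u|^2+\frac{W(u)}{\ep^2},
\]
\[
ju=\im(\bar u\,du),\qquad Ju=du^1\wedge du^2=\tfrac12\,d(ju).
\]
The potential $W:\C\to[0,\infty)$ is continuous, vanishes exactly on the unit circle, and satisfies, for some $q\ge2$,
\[
\liminf_{|z|\to\infty}\frac{W(z)}{|z|^q}>0,\qquad \liminf_{|z|\to1}\frac{W(z)}{(1-|z|)^2}>0 .
\]
By continuity there is then $c>0$ such that
\begin{equation}\label{W}
W(z)\ge c\,\bigl||z|-1\bigr|^2+c\,\bigl||z|-1\bigr|^q\qquad(z\in\C).
\end{equation}

We identify a $2$-covector $B$ with its skew-symmetric matrix. In a suitable orthonormal basis, $B=\sum_{l\le n/2}\mu_l\,e^{2l-1}\wedge e^{2l}$. We set
\begin{equation}\label{mass}
|B|_*=\tfrac12\tr\sqrt{B^TB}=\sum_l|\mu_l| .
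\end{equation}
This is the largest norm that agrees with the Euclidean norm on simple covectors, that is, the \emph{mass norm} \cite[1.8.1]{F}. For $n\le3$ it is the Euclidean norm.

Measure-valued forms on $\Omega$ are always assumed to have finite total variation. For a measure-valued $2$-form $J$, we write $\|J\|$ for its total variation with respect to $|\cdot|_*$. We call $J$ \emph{exact} if it is the differential of a measure-valued $1$-form. For $1\le p<\infty$, the norm of $W^{-1,p}$ is the one dual to the $W^{1,p'}$ norm on $C_c^\infty(\Omega)$. Let
\[
\cA_0=\{(J,v):\ J\text{ is an exact measure-valued $2$-form},\ v\in L^2(\Lambda^1\Omega)\},
\]
\[
E(J,v)=\|J\|+\tfrac12\|v\|_{L^2}^2 .
\]
Throughout, $L=|\log\ep|$ and $g=g_\ep$. The three scaling regimes and their constraints are
\[
\begin{array}{lll}
(S_1)\quad& L\ll g\ll L^2,\qquad& \cA_1=\{(J,v)\in\cA_0: dv=0\},\\[2pt]
(S_2)& g=L^2,& \cA_2=\{(J,v)\in\cA_0: 2J=dv\},\\[2pt]
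(S_3)& L^2\ll g\ll\ep^{-2},\qquad& \cA_3=\{(J,v)\in\cA_0: J=0\}.
\end{array}
\]

\begin{theorem}
Let $n\ge2$ and $L\ll g\ll\ep^{-2}$.

\smallskip\noindent
{\rm(i)} If $E_\ep(u_\ep)\le Kg$, there is $(J,v)\in\cA_0$ such that, along a subsequence,
\begin{gather}
|u_\ep|\to1\ \text{ in }L^q,\qquad
\frac{ju_\ep}{|u_\ep|\sqrt g}\rightharpoonup v\ \text{ in }L^2,\qquad
\frac{ju_\ep}{\sqrt g}\rightharpoonup v\ \text{ in }L^{\frac{2q}{q+2}},\label{c1}\\
\frac Lg\,Ju_\ep\to J\ \text{ in }W^{-1,p}\quad\text{for all }1\le p<\frac n{n-1},\label{c2}\\
\liminf_{\ep\to0}\frac{E_\ep(u_\ep)}g\ge E(J,v).\label{c3}
\end{gather}
In the regime $(S_m)$, $m=1,2,3$, the limit belongs to $\cA_m$.

\smallskip\noindent
{\rm(ii)} In the regime $(S_m)$, for every $(J,v)\in\cA_m$ there are $u_\ep\in H^1(\Omega;\C)$ with $|u_\ep|\le1$ such that \eqref{c1} and \eqref{c2} hold and $E_\ep(u_\ep)/g\to E(J,v)$.
\end{theorem}

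\subsection{Previous results}
For $n=2$ the theorem is due to Jerrard and Soner \cite{JS2}; see also Sandier and Serfaty \cite{SSbook}. For $n=3$ it is the main theorem of Baldo, Jerrard, Orlandi and Soner \cite[Theorem 2]{BJOS}. The scale $g=L$, which we do not consider, is treated in \cite{JS1,ABO}.

The known proofs of compactness and of the lower bound rest on the vortex ball construction of Jerrard \cite{J} and Sandier \cite{S}. This is combined with a Jacobian estimate \cite{JS1} and carried to higher dimensions either by slicing, as in the product estimate of Sandier and Serfaty \cite{SS}, or by polyhedral approximation on a well-chosen grid \cite{ABO,BJOS}. Rom\'an \cite{R} gives a quantitative version in three dimensions.

The hardest part of \cite{BJOS} is the upper bound. It uses a rational finite element approximation, Hodge decompositions, a discretization of the vorticity into well-separated polygonal lines by minimal connections, and pointwise estimates for their Biot--Savart fields. I know of no other proof. Fortuna and Garroni \cite{FG} give a different polygonal approximation of divergence-free fields, for line-tension energies, which do not contain the interaction between lines.

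For $n\ge4$ the problem is left open in \cite[Remark 8]{BJOS}. There the lower bound is obtained with the smaller comass norm, and the mass norm is conjectured to be the correct one.

\subsection{What is new}
We give new proofs of both halves of \cite[Theorem 2]{BJOS}, with its full hypotheses and conclusions. The same proofs settle the conjecture for $n\ge4$. No result from Ginzburg--Landau theory is quoted. Beyond basic measure theory, Sobolev spaces and Gaussian vectors, we use the theorems of Stokes and Plancherel, and de Rham's theorem once, to check that the limit $J$ is exact. We do not revisit the variant and the application given in \cite[Theorems 3 and 4]{BJOS}.

\emph{Lower bound.} The circulation of $ju/2\pi$ around a circle is nearly an integer, so it is essentially bounded by its own square. Integrated over all centres and radii, the square is a Fourier multiplier. This gives the Jacobian estimate, the sharp constant, and the splitting of the energy between $J$ and $v$. It replaces vortex balls, slicing and grids. The integration over all discs is modelled on the decomposition of the Coulomb energy by Fefferman and de la Llave \cite{FdL}. The resulting inequality \eqref{plane} is a form of the product estimate of \cite{SS}, so for $n\ge4$ the main new assertion is (ii).

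\emph{Upper bound.} Given a large $1$-form $A$, we write down a map $F$ into the unit sphere of $\C^N$ for which $|dF-iAF|^2$ is at most about $|dA|_*$. We then project $F$ onto a random complex line and normalize. The construction is local, so the topology of $\Omega$ plays no role, and there are no vortex lines to connect or to keep apart. The ingredients come from other subjects: inducing a connection from a sphere \cite{NR}, Gaussian peak sections \cite{D}, Gaussian random sections \cite{SZ}, and averaging over projections \cite{HKL}.

\section{Smoothing up to the boundary}

We begin with a routine lemma that deals with the Lipschitz boundary.

\begin{lemma}\label{smooth}
For small $t>0$ there are an open set $V_t\supset\overline\Omega$ and a linear map $T_t$ from measure-valued forms on $\Omega$ to smooth forms on $V_t$ such that:
\begin{itemize}
\item[(a)] $dT_t\omega=T_t\,d\omega$ on $V_t$ whenever $\omega$ and $d\omega$ are measure-valued forms.
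\item[(b)] For $v\in L^2$ and every measure-valued $2$-form $J$, as $t\to0$,
\[
T_tv\to v\text{ in }L^2(\Omega),\qquad T_tJ\to J\text{ in }W^{-1,1},\qquad \limsup\int_\Omega|T_tJ|_*\le\|J\| .
\]
\end{itemize}
Moreover:
\begin{itemize}
\item[(c)] A measure-valued $2$-form that is a distributional limit of exact ones is exact.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many open sets $O_l$, with vectors $X_l$, such that $x+t(X_l+z)\in\Omega$ for $x\in O_l\cap\overline\Omega$, $|z|\le1$ and all small $t>0$. (In a boundary chart take a long inward vertical vector, and in the interior take $0$.) Let $\chi_l\in C_c^\infty(O_l)$ be a partition of unity on $\overline\Omega$, and put $X=\sum\chi_lX_l$. For small $t$, the map $\Phi_t=\mathrm{id}+tX$ is a diffeomorphism of $\R^n$.

If $x\in\overline\Omega$ and $|z|\le1$, then $\Phi_t(x)+tz$ is reached from $x$ by the successive steps $t\chi_l(x)(X_l+z)$. For small $t$, each step with $\chi_l(x)>0$ starts in $O_l\cap\overline\Omega$ and therefore ends in $\Omega$. So the open set
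\[
V_t=\{x:\ \Phi_t(x)+tz\in\Omega\text{ for all }|z|\le1\}
\]
contains $\overline\Omega$. Let $\rho_t$ be a standard radial mollifier of radius $t$, extend $\omega$ by zero, and put
\[
T_t\omega=\Phi_t^*(\rho_t*\omega).
\]
Then (a) is immediate. Part (b) follows from the usual properties of mollifiers, since $\Phi_t\to\mathrm{id}$ in $C^1$. For the $W^{-1,1}$ convergence, note that the adjoint satisfies $\|T_t^*\phi-\phi\|_\infty\le Ct\|\phi\|_{C^1}$ on test forms.

For (c), let $J$ be such a limit, so that $dJ=0$, and fix $t$. On $V_t$ the form $T_tJ$ is a locally uniform limit of smooth exact forms, so its periods vanish. By de Rham's theorem it has a smooth primitive on $V_t$, which is bounded on $\Omega$. Next, $T_s$ is the average over $z$, with weight $\rho_1(z)$, of the pull-backs by $x\mapsto x+s(X(x)+z)$. Cartan's homotopy formula therefore gives $\partial_sT_sJ=dc_s$ in $\Omega$, where
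\[
c_s(x)(\xi)=\int_\Omega\rho_s\bigl(y-\Phi_s(x)\bigr)\,J(dy)\Bigl(\frac{y-x}s,\,D\Phi_s(x)\xi\Bigr).
\]
(For $s$ away from $0$ only a compact subset of $\Omega$ is involved, so the formula passes from smooth closed forms to $J$ by mollification.) Since $|y-x|\le Cs$ in the integral, $\|c_s\|_{L^1(\Omega)}\le C\|J\|$. Hence $J=T_tJ-d\int_0^tc_s\,ds$ is exact.
\end{proof}

\section{Compactness and the lower bound}

To a map $u$ we associate
\[
k=\frac{ju}{|u|}\quad(k=0\text{ where }u=0),\qquad h=\bigl||u|-1\bigr|\,|\nabla u| .
\]
Then $|k|\le|\nabla u|$ and $|ju-k|\le h$. By \eqref{W} and the Cauchy--Schwarz inequality,
\begin{equation}\label{h}
\int_\Omega h\le C\ep\,E_\ep(u).
\end{equation}

\begin{lemma}[One circle]\label{one}
If $u$ is smooth near an oriented circle $\gamma$, then, with an absolute constant $C$,
\[
\Bigl|\int_\gamma ju\Bigr|\le\frac1{2\pi}\Bigl(\int_\gamma k\Bigr)^2+C\int_\gamma h\,ds .
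\]
\end{lemma}

\begin{proof}
Put $t=\frac1{2\pi}\int_\gamma k$ and $H=\int_\gamma h\,ds$. We claim that $\dist(t,\Z)\le8H$. There are three cases.
\begin{itemize}
\item If $|u|\ge\frac12$ on $\gamma$, then $\frac1{2\pi}\int_\gamma ju/|u|^2$ is an integer, the winding number, and $\bigl|k-ju/|u|^2\bigr|\le2h$.
\item If $|u|\le\frac34$ on $\gamma$, then $|k|\le4h$.
\item Otherwise $|u|$ passes from $\frac12$ to $\frac34$ along $\gamma$, so $H\ge\frac1{16}$.
\end{itemize}
The claim holds in each case. The lemma follows because $|t|\le t^2+\dist(t,\Z)$ for every real $t$, and $|ju-k|\le h$.
\end{proof}

Fix orthonormal vectors $e_1,e_2$ and use them as the first two coordinate directions. Let $D_r(x)$ be the two-dimensional disc with centre $x$ and radius $r$ parallel to $e_1,e_2$. For a $1$-form $\omega\in L^2(\R^n)$ put
\[
\Gamma_r\omega(x)=\int_{\partial D_r(x)}\omega,\qquad
Q_R(\omega)=\frac1{4\pi^2}\int_0^R\|\Gamma_r\omega\|_{L^2(\R^n)}^2\,\frac{dr}{r^3}.
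\]
The operator $\Gamma_r$ is a convolution with a finite vector measure, so it is well defined on $L^2$.

\begin{lemma}[All circles]\label{all}
We have $Q_\infty(\omega)\le\frac12\int_{\R^n}(\omega_1^2+\omega_2^2)$. In particular $\sqrt{Q_R}$ is a continuous seminorm on $L^2$, and $Q_R(\omega)\to0$ as $R\to0$ for each fixed $\omega$.
\end{lemma}

\begin{proof}
We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and write $\xi'=(\xi_1,\xi_2)$. Let $\beta(|\xi'|)$ be the Fourier transform of the indicator function of the unit disc in $\R^2$. Plancherel's theorem in $\R^2$ gives $2\pi\int_0^\infty\beta(s)^2s\,ds=(2\pi)^2\pi$, that is, $\int_0^\infty\beta(s)^2s\,ds=2\pi^2$. By Stokes' theorem,
\[
\widehat{\Gamma_r\omega}(\xi)=i\,r^2\beta(r|\xi'|)\,(\xi_1\hat\omega_2-\xi_2\hat\omega_1).
\]
Hence, for $\xi'\ne0$,
\[
\int_0^\infty|\widehat{\Gamma_r\omega}(\xi)|^2\frac{dr}{r^3}
=2\pi^2\,\frac{|\xi_1\hat\omega_2-\xi_2\hat\omega_1|^2}{|\xi'|^2}
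\le2\pi^2\bigl(|\hat\omega_1|^2+|\hat\omega_2|^2\bigr).
\]
Integrate in $\xi$ and use Plancherel's theorem in $\R^n$.
\end{proof}

\begin{proposition}[Jacobian estimate]\label{jac}
Let $u\in H^1(\Omega;\C)$, let $U\subset\Omega$ be open, and let $\phi\in C_c^\infty(U)$. For $0<r_0<R$ and $0<\alpha\le1$,
\[
\Bigl|\int\phi\,Ju(e_1,e_2)\Bigr|\le
\frac{\|\phi\|_\infty}{\log(R/r_0)}\Bigl(Q_R(\mathbf 1_Uk)+\frac C{r_0}\int_\Omega h\Bigr)
+R^\alpha[\phi]_\alpha\int_\Omega|\nabla u|^2 ,
\]
where $[\phi]_\alpha$ is the H\"older seminorm on $\R^n$ and $C$ is absolute.
\end{proposition}

\begin{proof}
The maps $u\mapsto Ju\in L^1$, $u\mapsto h\in L^1$ and $u\mapsto k\in L^2$ are continuous on $H^1$. (For $k$, use dominated convergence and the fact that $\nabla u=0$ a.e.\ on $\{u=0\}$.) So we may assume that $u$ is smooth.

Let $f=\mathbf 1_U\,Ju(e_1,e_2)$, so that $2|f|\le|\nabla u|^2$. For $r\le R$, let $f_r(x)$ and $\phi_r(x)$ be the averages of $f$ and $\phi$ over $D_r(x)$. Put $U_R=\{x:\dist(x,\R^n\setminus U)>R\}$. For $x\in U_R$, Stokes' theorem gives $2\pi r^2f_r(x)=\int_{\partial D_r(x)}ju$. By Lemma \ref{one} and Fubini's theorem,
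\[
\int_{U_R}|f_r|\le\frac1{4\pi^2r^2}\,\|\Gamma_r(\mathbf 1_Uk)\|_{L^2}^2+\frac Cr\int_\Omega h .
\]
Next, $\int\phi f=\int\phi f_r+\int(\phi-\phi_r)f$. We have $|\phi-\phi_r|\le R^\alpha[\phi]_\alpha$ everywhere, $|\phi|\le R^\alpha[\phi]_\alpha$ outside $U_R$, and $\|f_r\|_{L^1}\le\|f\|_{L^1}$. Therefore
\[
\Bigl|\int\phi f\Bigr|\le\|\phi\|_\infty\int_{U_R}|f_r|+2R^\alpha[\phi]_\alpha\|f\|_{L^1}.
\]
Combine the two displayed inequalities and average over $r\in(r_0,R)$ with respect to $dr/r$.
\end{proof}

\begin{proof}[Proof of part {\rm(i)} of the Theorem]
Put $v_\ep=ju_\ep/(|u_\ep|\sqrt g)$ and $J_\ep=\frac LgJu_\ep$.

\emph{Compactness.} By \eqref{W}, $\int||u_\ep|-1|^q\le C\ep^2g\to0$. Also
\begin{equation}\label{vbound}
\tfrac12\|v_\ep\|_{L^2}^2\le E_\ep(u_\ep)/g\le K,
\end{equation}
so $v_\ep\rightharpoonup v$ in $L^2$ along a subsequence. By H\"older's inequality, $ju_\ep/\sqrt g-v_\ep=(|u_\ep|-1)v_\ep\to0$ in $L^{2q/(q+2)}$. This proves \eqref{c1}.

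Apply Proposition \ref{jac} with $R=e^{-\sqrt L}$ and $r_0=\ep/R$, and multiply by $L/g$. We have $\log(R/r_0)=L-2\sqrt L$, $\ep/r_0\to0$ and $LR^\alpha\to0$. Using \eqref{h}, \eqref{vbound} and Lemma \ref{all}, we get
\begin{equation}\label{key}
\Bigl|\int\phi\,J_\ep(e_1,e_2)\Bigr|\le\|\phi\|_\infty\,Q_R(\mathbf 1_Uv_\ep)+o(1)\,\|\phi\|_{C^{0,\alpha}}
\qquad\bigl(\phi\in C_c^\infty(U)\bigr),
\end{equation}
where $o(1)$ does not depend on $\phi$, and $Q_R(\mathbf 1_Uv_\ep)\le K$.

Take $U=\Omega$ and let $(e_1,e_2)$ run through the pairs of coordinate directions. For every $\alpha$, the $J_\ep$ are then uniformly bounded functionals on $C_c^\infty(\Omega)$ with the $C^{0,\alpha}$ norm. If $1<p<\frac n{n-1}$, then $p'>n$, and $W_0^{1,p'}(\Omega)$ embeds compactly in $C^{0,\alpha}$ for $\alpha<1-n/p'$. By duality, $(J_\ep)$ is precompact in each such $W^{-1,p}$. Along a further subsequence, \eqref{c2} therefore holds for some distribution $J$. The case $p=1$ follows from the others.

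\emph{Lower bound.} Since $R\to0$, Lemma \ref{all} gives $Q_R(\mathbf 1_Uv)\to0$. By the triangle inequality for $\sqrt{Q_R}$,
\[
Q_R(\mathbf 1_Uv_\ep)=Q_R\bigl(\mathbf 1_U(v_\ep-v)\bigr)+o(1).
\]
Insert this in \eqref{key} and apply Lemma \ref{all} again. We find that $J$ is a finite measure and that
\begin{equation}\label{plane}
|J(e_1,e_2)|(U)\le\liminf_{\ep\to0}\frac12\int_U\Bigl(|(v_\ep-v)(e_1)|^2+|(v_\ep-v)(e_2)|^2\Bigr)
\end{equation}
for every open $U\subset\Omega$ and every orthonormal pair $e_1,e_2$.

Given $U$, choose an orthonormal basis in which the $2$-covector $J(U)$ has the normal form used in \eqref{mass}. Summing \eqref{plane} over the pairs $(e_{2l-1},e_{2l})$ gives
\[
|J(U)|_*\le\liminf_{\ep\to0}\frac12\int_U|v_\ep-v|^2 .
\]
By regularity of finite measures, $\|J\|$ is the supremum of $\sum_l|J(U_l)|_*$ over finite families of disjoint open sets $U_l\subset\Omega$. Hence
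\[
\|J\|\le\liminf_{\ep\to0}\tfrac12\|v_\ep-v\|_{L^2}^2
=\liminf_{\ep\to0}\tfrac12\|v_\ep\|_{L^2}^2-\tfrac12\|v\|_{L^2}^2 .
\]
Together with \eqref{vbound}, this proves \eqref{c3}.

\emph{Constraints.} We have $2J_\ep=(L/\sqrt g)\,d(ju_\ep/\sqrt g)$. So $J$ is exact by Lemma \ref{smooth}(c). Passing to the limit in the same identity gives $dv=0$ in $(S_1)$, $2J=dv$ in $(S_2)$, and $J=0$ in $(S_3)$.
\end{proof}

\section{The upper bound}

\begin{lemma}[A map into a sphere]\label{sphere}
Let $B$ be a smooth $2$-form on an open set $V\supset\overline\Omega$, and let $\delta>0$. There is $\lambda_0$ with the following property. If $\lambda\ge\lambda_0$ and $A$ is any smooth real $1$-form on $V$ with $dA=\lambda B$, then there are an integer $N$ and a smooth map $F:\overline\Omega\to\C^N$ such that
\begin{equation}\label{F}
|F|=1,\qquad|dF-iAF|^2\le\lambda\,(|B|_*+\delta)\qquad\text{on }\overline\Omega .
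\end{equation}
\end{lemma}

\begin{proof}
We first construct a map into the unit sphere of $L^2(\R^n;\C)$. Its value at $x$ is, up to a cut-off, a Gaussian ground state for the constant magnetic field $\lambda B(x)$.

\emph{The modulus.} Let $\tau=\delta/(2n)$ and define the smooth functions
\[
M(x)=\tfrac12\bigl(B(x)^TB(x)+\tau^2I\bigr)^{1/2},\qquad
\psi_0(x,\zeta)=\bigl(\pi^{-n}\det M(x)\bigr)^{1/4}e^{-\zeta\cdot M(x)\zeta/2}.
\]
Then $\psi_0^2\,d\zeta$ is a probability measure on $\R^n$ with covariance $\frac12M^{-1}$. Since $\nabla_\zeta\psi_0=-M\zeta\,\psi_0$ and $\frac12|B\zeta|\le|M\zeta|$,
\[
\int\Bigl(|\nabla_\zeta\psi_0|^2+\tfrac14|B\zeta|^2\psi_0^2\Bigr)d\zeta
\le2\int|M\zeta|^2\psi_0^2\,d\zeta=\tr M\le|B|_*+\frac\delta4 .
\]
Cut off $\psi_0$ smoothly at a large radius in $\zeta$ and renormalize. This gives a smooth real function $\psi(x,\zeta)$, supported in a fixed ball in $\zeta$, such that for all $x\in\overline\Omega$
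\begin{equation}\label{psi}
\int\psi^2\,d\zeta=1,\qquad
\int\Bigl|\nabla_\zeta\psi+\tfrac i2\,\psi\,B(x)\zeta\Bigr|^2d\zeta\le|B(x)|_*+\frac\delta2 .
\end{equation}

\emph{The phase.} For $x\in\overline\Omega$ and $y$ near $x$, put $z=x-y$ and $\theta(x,y)=\int_0^1A(y+sz)\cdot z\,ds$. Differentiate in $x$ and subtract $A(x)=\int_0^1\frac d{ds}\bigl[sA(y+sz)\bigr]ds$. Since $\partial_lA_m-\partial_mA_l=\lambda B_{lm}$, we get
\begin{equation}\label{theta}
\nabla_x\theta-A(x)=\lambda\int_0^1s\,B(y+sz)z\,ds=\frac\lambda2B(x)z+O(\lambda|z|^2).
\end{equation}
The implied constant depends on $B$ but not on $A$.

\emph{The map.} With $\zeta=\sqrt\lambda\,(x-y)$, set
\[
f(x,y)=\lambda^{n/4}\,\psi(x,\zeta)\,e^{i\theta(x,y)} .
\]
For large $\lambda$ the phase is defined on the support of $\psi$. So $\mathcal F(x)=f(x,\cdot)$ is a smooth map from $\overline\Omega$ to the unit sphere of $L^2(\R^n;\C)$. By \eqref{theta},
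\[
(\nabla_x-iA(x))f=\lambda^{n/4}e^{i\theta}\Bigl[\sqrt\lambda\,\Bigl(\nabla_\zeta\psi+\tfrac i2\,\psi\,B(x)\zeta\Bigr)+O(1)\Bigr].
\]
The term $O(1)$ is supported in a fixed ball in $\zeta$ and is bounded independently of $\lambda$ and $A$. By \eqref{psi}, $\|d\mathcal F-iA\mathcal F\|^2\le\lambda(|B|_*+\frac34\delta)$ on $\overline\Omega$ once $\lambda\ge\lambda_0$.

Finally, fix $\lambda$ and $A$, and let $\Pi_N$ be the projection onto the first $N$ vectors of an orthonormal basis of $L^2$. Then $\Pi_N\to I$ uniformly on compact sets, in particular on the ranges of $\mathcal F$ and of its first derivatives. So $F=\Pi_N\mathcal F/\|\Pi_N\mathcal F\|$ tends to $\mathcal F$ in $C^1(\overline\Omega)$, and it satisfies \eqref{F} for large $N$.
\end{proof}

Let now $F:\overline\Omega\to\C^N$ be any smooth map with $|F|=1$. Then $\sum_m\bar F_m\,dF_m=ia$ for a real $1$-form $a$. Put $G=dF-iaF$. We have $\sum_m\bar F_mG_m=0$, and hence
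\begin{equation}\label{pyth}
|dF-iAF|^2=|G|^2+|a-A|^2\qquad\text{for every real $1$-form }A .
\end{equation}
Let $\xi_1,\dots,\xi_N$ be independent complex Gaussian variables with density $\pi^{-1}e^{-|\xi|^2}$. For $0<\ep<1$ define the random Lipschitz map
\begin{equation}\label{u}
u=P(w),\qquad\text{where}\quad w=\sum_m\xi_mF_m,\qquad P(z)=\frac z{\max(|z|,\ep)} .
\end{equation}

\begin{lemma}[Random projection]\label{random}
At every point of $\Omega$,
\[
\EE\,e_\ep(u)\le\tfrac12|a|^2+\tfrac12\bigl(L+\tfrac32\bigr)|G|^2+\max_{|z|\le1}W(z),
\qquad
\EE\,|ju-a|\le\ep^2|a|+\sqrt\pi\,|G| .
\]
\end{lemma}

\begin{proof}
Fix the point. We have $dw=iaw+\eta$, where $\eta=\sum_m\xi_mG_m$. The pair $(w,\eta)$ is a complex-linear image of $\xi$, and $\EE[\bar w\eta]=\sum\bar F_mG_m=0$. So $\eta$ is independent of $w$. Each component of $\eta$ has a rotation-invariant law in $\C$, and $\EE|\eta|^2=|G|^2$. The variable $|w|^2$ has density $e^{-s}$ on $(0,\infty)$. In particular $|w|\ne\ep$ almost surely, and
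\[
\mathbb P(|w|<\ep)\le\ep^2,\qquad\EE\,|w|^{-1}=\sqrt\pi .
\]

Since $P$ commutes with rotations, $DP(w)(iw)=iP(w)$. Thus
\begin{equation}\label{du}
du=iau+DP(w)\eta .
\end{equation}
The squared Hilbert--Schmidt norm $|DP(z)|^2$ equals $2\ep^{-2}$ for $|z|<\ep$ and $|z|^{-2}$ for $|z|>\ep$. Therefore
\[
\EE\,|DP(w)|^2\le2+\int_{\ep^2}^\infty e^{-s}\,\frac{ds}s\le2L+3 .
\]
Square \eqref{du} and average first over $\eta$. The cross term vanishes, and rotation invariance gives
\[
\EE\,|du|^2=|a|^2\,\EE|u|^2+\tfrac12|G|^2\,\EE|DP(w)|^2\le|a|^2+\bigl(L+\tfrac32\bigr)|G|^2 .
\]
Since $|u|\le1$, and $W(u)=0$ unless $|w|<\ep$, the first estimate follows. By \eqref{du} we also have
\[
|ju-a|\le|a|\,\mathbf 1_{\{|w|<\ep\}}+|\eta|/|w| .
\]
Taking expectations and using independence gives the second estimate.
\end{proof}

\begin{proof}[Proof of part {\rm(ii)} of the Theorem]
For $u\in H^1(\Omega;\C)$ with $|u|\le1$, put
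\[
\Delta_\ep(u;J,v)=\Bigl\|\frac{ju}{\sqrt g}-v\Bigr\|_{L^1}
+\Bigl\|\frac LgJu-J\Bigr\|_{W^{-1,1}}
+\Bigl(\frac{E_\ep(u)}g-E(J,v)\Bigr)_+ .
\]
It suffices to prove that
\begin{equation}\label{goal}
\inf_u\Delta_\ep(u;J,v)\to0\qquad\text{as }\ep\to0 .
\end{equation}
Indeed, suppose that $\Delta_\ep(u_\ep;J,v)\to0$. Then part (i) applies to every subsequence of $(u_\ep)$, and the limit it provides must be $(J,v)$. So \eqref{c1}--\eqref{c3} hold for the whole family, and $E_\ep(u_\ep)/g\to E(J,v)$.

Write $J=\frac12db$ with $b$ measure-valued. By Lemma \ref{smooth}(b) and the triangle inequality, it is enough to prove \eqref{goal} for each pair $(T_tJ,T_tv)$. By Lemma \ref{smooth}(a), we may therefore assume that $v$, $b$ and $J=\frac12db$ are smooth on an open set $V\supset\overline\Omega$ and satisfy the constraint of $\cA_m$ on $V$. Define
\[
\begin{array}{llll}
\lambda=g/L,\quad&A=\sqrt g\,v+\lambda b,\quad&B=db\quad&\text{in the regime }(S_1),\\[2pt]
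\lambda=\sqrt g,&A=\sqrt g\,v,&B=dv&\text{in the regimes }(S_2),(S_3).
\end{array}
\]
In all cases $dA=\lambda B$ with $B$ independent of $\ep$. Also $\lambda\to\infty$, and $\lambda=\min(g/L,\sqrt g)$ for small $\ep$. Moreover
\begin{equation}\label{unif}
\frac A{\sqrt g}\to v,\qquad\frac L{2g}\,dA=\frac{\lambda L}{2g}\,B\to J\qquad\text{uniformly on }\overline\Omega .
\end{equation}

Fix $\delta>0$. For small $\ep$, take $F$ from Lemma \ref{sphere} and $u$ from \eqref{u}. By \eqref{F} and \eqref{pyth},
\[
|G|^2\le\lambda(|B|_*+\delta),\qquad|a-A|\le C\sqrt\lambda ,
\]
with $C$ independent of $\ep$. In particular $a/\sqrt g\to v$ uniformly. Consider the nonnegative random variables
\[
Y=E_\ep(u)/g,\qquad Z=\|ju-A\|_{L^1}/\lambda .
\]
By Lemma \ref{random}, Fubini's theorem and \eqref{unif},
\begin{align*}
\EE\,Y&\le\frac1{2g}\int_\Omega|a|^2+\frac{\lambda(L+\frac32)}{2g}\int_\Omega(|B|_*+\delta)+\frac Cg
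\le E(J,v)+\frac\delta2|\Omega|+o(1),\\
\EE\,Z&\le\frac C\lambda\bigl(\sqrt\lambda+\ep^2\sqrt g\bigr)\le C\lambda^{-1/2}.
\end{align*}
For each $\ep$ choose a value of $\xi$ at which $Y+\lambda^{1/4}Z$ does not exceed its expectation. For the resulting maps $u$,
\[
Y\le E(J,v)+\frac\delta2|\Omega|+o(1),\qquad Z=O(\lambda^{-1/4}).
\]
Since $\lambda\le\sqrt g$, $\lambda\le g/L$ and $Ju=\frac12d(ju)$,
\[
\Bigl\|\frac{ju-A}{\sqrt g}\Bigr\|_{L^1}+\Bigl\|\frac LgJu-\frac L{2g}\,dA\Bigr\|_{W^{-1,1}}\le CZ\to0 .
\]
With \eqref{unif}, this gives $\limsup_{\ep\to0}\Delta_\ep(u;J,v)\le\frac\delta2|\Omega|$. Since $\delta$ is arbitrary, \eqref{goal} follows.
\end{proof}

\end{document}
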